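\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hl}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Modified Benjamin-Ono equation in $L^2$]{Global bounds and generic well-posedness for the defocusing modified Benjamin-Ono equation in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
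We prove that real-valued $H^\infty$ solutions of the defocusing modified Benjamin-Ono equation satisfy $\norm{u}_{L^6(\R^2)}\le C$ and $\sup_{t}\norm{u(t)}_{\dot H^s}\le C\norm{u(0)}_{\dot H^s}$ for every $s\ge0$. The constants depend only on $s$ and on the mass, which may be arbitrarily large. Hence every datum in the scaling-critical space $L^2$ has a global solution in $C(\R:L^2)\cap L^6(\R^2)$. We also prove that for every $s\ge 0$ the solution map extends continuously to a dense $G_\delta$ subset of $H^s$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the Cauchy problem for the defocusing modified Benjamin-Ono (mBO) equation
\begin{equation}\label{mBO}
u_t+\Hl u_{xx}+(u^3)_x=0,\qquad u(x,0)=\phi(x),
\end{equation}
where $u:\R^2\to\R$ and $\Hl$ is the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$. We write $D=\Hl\pa_x$ for the operator with symbol $|\xi|$. The flow conserves the mass $\norm{u}_{L^2}^2$ and the energy
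\[
E(u)=\int_\R \tfrac12 uDu+\tfrac14u^4\,dx .
\]
By defocusing we mean that the two terms of $E$ have the same sign. The equation is invariant under
\begin{equation}\label{scaling}
u(x,t)\mapsto\la^{1/2}u(\la x,\la^2t),
\end{equation}
so the critical space is $L^2$.

Local well-posedness in $H^s$ was proved for $s\ge1$ by Kenig and Koenig \cite{KK} and for $s>1/2$ by Molinet and Ribaud \cite{MR}. Kenig and Takaoka \cite{KT} reached $s\ge1/2$, with a time of existence that depends only on the $H^{1/2}$ norm. In particular $H^\infty$ data give global $H^\infty$ solutions of \eqref{mBO}. Below the energy space, Guo \cite{Guo} proved local in time a priori bounds in $H^s$ for $s>1/4$, for both signs of the nonlinearity. He conjectured that the solution map extends continuously to $H^s$ in that range. Schippa \cite{Schippa} obtained similar bounds on the circle. We refer to \cite{Byars} for a recent account. The closely related derivative Schr\"odinger equation is globally well-posed in $L^2$ \cite{HKNV}, but the proof relies on complete integrability, which is not known for \eqref{mBO}.

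The cubic nonlinearity is of long range, and this makes the long time behavior delicate as well. Decay is known for small, localized and regular data \cite{HN,Byars}. Ifrim and Tataru \cite{IT1,IT4} proved global $L^6$ bounds for a large class of cubic defocusing flows with small non-localized data; see also \cite{IMT}. The large data results for related equations concern higher powers, where solutions scatter and a perturbation theory is available. Dodson \cite{Dod1} treated the mass-critical generalized KdV equation in $L^2$. Kim and Kwon \cite{KimKwon} and Campos, Linares and Santos \cite{CLS} treated generalized Benjamin-Ono equations of degree at least five in the energy space.

Our main result gives a priori bounds for \eqref{mBO} down to the critical regularity, uniformly in time and for data of any size.

\begin{theorem}\label{thm1}
Let $M>0$ and $s\ge0$. If $\phi\in H^\infty$ and $\norm{\phi}_{L^2}^2\le M$, then the solution of \eqref{mBO} satisfies
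\begin{equation}\label{main}
\norm{u}_{L^6(\R^2)}\le C(M),\qquad \sup_{t\in\R}\norm{u(t)}_{\dot H^s}\le C(M,s)\norm{\phi}_{\dot H^s}.
\end{equation}
\end{theorem}

Thus no Sobolev norm can grow. The proof also controls the high frequency tails of $u$, and this has the following consequence. We give $C(\R:H^s)$ the topology of uniform convergence on compact time intervals.

\begin{theorem}\label{thm2}
Let $s\ge0$.

(a) Existence. Let $\phi\in H^s$, and let $\phi_\nu\in H^\infty$ converge to $\phi$ in $H^s$. Then the solutions $u_\nu$ form a precompact subset of $C(\R:H^s)$. Every limit $u\in C(\R:H^s)\cap L^6(\R^2)$ solves \eqref{mBO} in the sense of distributions, conserves the mass, and satisfies \eqref{main}.

(b) Generic well-posedness. There is a set $\mathcal G$, independent of $s$, with $H^2\subset\mathcal G\subset L^2$, such that $\mathcal G\cap H^s$ is a dense $G_\delta$ subset of $H^s$. For $\phi\in\mathcal G\cap H^s$ the whole sequence $u_\nu$ converges, and the limit depends only on $\phi$. The resulting map $\mathcal G\cap H^s\to C(\R:H^s)$ is continuous.
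\end{theorem}

\begin{remark}
For the defocusing sign, Theorem \ref{thm2} establishes a generic form of Guo's conjecture, globally in time and for all $s\ge0$. We do not prove that $\mathcal G$ contains every element of $H^s$ when $s<1/2$, so the conjecture as stated is not settled here. For the focusing sign both bounds in \eqref{main} are false, because there are solitary waves and blow-up solutions \cite{MP}.
\end{remark}

We now describe the proof. No stability theory is available in $L^2$, so we cannot use concentration compactness. We work with a single smooth solution and never compare two solutions. To each frequency $\la_k$ we attach three scale invariant numbers: the initial mass $a_k$, a space-time norm $N_k$, and the number $\tau_k$ of time intervals of length $\la_k^{-2}$ on which the amplitude at that frequency is not small. Denoting frequency envelopes by a tilde, we will show that
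\begin{equation}\label{scheme}
\left\{\begin{array}{l}
\wt N_k\les \wt a_k+\wt\tau_k;\\[2pt]
\tau_k\les(\la_n/\la_k)^2(1+\wt N_n)\quad\text{if }\la_k\ll\la_n;\\[2pt]
\norm{u_{\le n}}_{L^2_x}^2\text{ and }\la_n^{-1}E(u_{\le n})\text{ vary by }O(\wt N_n).
\end{array}\right.
\end{equation}

The first and third estimates build on the method of Ifrim and Tataru \cite{IT1}. That method combines quartic corrections of densities and fluxes, in the spirit of \cite{CKSTT1,KochTataru,Guo}, with the interaction Morawetz identities of \cite{CGT,PV}. The idea that the defocusing sign produces the $L^6$ norm in the corrected identity is theirs. Here we must replace small mass by small amplitude, in the presence of a large low frequency background. The recursive form of the estimate is modelled on the long-time Strichartz estimates of Dodson \cite{Dod1,Dod2}.

The second estimate comes from Tao's observation \cite{Tao} that energy travels faster than mass. It was put in a localized interaction form by Dodson \cite{Dod1} and, for Benjamin-Ono dispersion, by Kim and Kwon \cite{KimKwon}. Those arguments use the compactness of a minimal counterexample, and our main new step is to do without it. Localizing to a radius $R$ costs $O(R^{-3})$ per unit time, whatever the solution does. We let $R$ grow like the square root of the distance to the nearest time of concentration, and we show that each concentration gains more than it costs by an unbounded factor. A time dependent radius, chosen differently, appears in \cite{Dod2}.

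Finally, we deduce $\sum_k\tau_k\les1$ from \eqref{scheme} by induction on the mass lying above a gap in frequency. This is a relative of the induction on energy in \cite{Bourgain,CKSTT2}.

Section 2 contains the notation and Section 3 some multilinear estimates. In Section 4 we construct the corrected densities and prove the third estimate in \eqref{scheme}. The first two are proved in Sections 5 and 6. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 7 and 8.

\section{Notation and Definitions}

We fix $M\ge1$ and $A\ge4$. Until Section 8, $u$ is a real-valued $H^\infty$ solution of \eqref{mBO} with mass at most $M$. We fix a compact time interval $I$ and a time $t_0\in I$. Implicit constants may depend on $M$ and $A$, but never on $u$, $I$ or $t_0$. We write $L^p$ for $L^p(\R\times I)$, $L^p(I')$ for $L^p(\R\times I')$, and $L^p_x$ for $L^p(\R)$. Spatial translates are denoted by $f^h=f(\cdot-h)$.

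Let $0<\delta\le10^{-4}$ be a small absolute constant, to be fixed in Section 5, and let $\la_k=(1+\delta)^k$ for $k\in\Z$. Choose a smooth $\varphi\ge0$, supported in $[\la_{-1},\la_1]$, such that the functions $\chi_k(\xi)=\varphi(\xi/\la_k)^3$ sum to $1$ on $(0,\infty)$. Let $\beta_k(\xi)=\sum_{j\le k}\chi_j(|\xi|)$ for $\xi\ne0$, and $\beta_k(0)=1$. Then $\beta_k=1$ for $|\xi|\le\la_k$ and $\beta_k=0$ for $|\xi|\ge\la_{k+1}$. Let $P_k$ and $P_{\le k}$ have the symbols $\chi_k(|\xi|)$ and $\beta_k(\xi)$. We set
\[
\widehat{v_k}=\chi_k\widehat u,\qquad u_k=P_ku=v_k+\overline{v_k},\qquad u_{\le k}=P_{\le k}u .
\]

For a symbol $m$ on $\R^n$ let
\[
\La[m](f_1,\dots,f_n)(x)=(2\pi)^{-n}\int e^{ix\sigma}m(\xi)\prod_{j}\widehat{f_j}(\xi_j)\,d\xi,\qquad \sigma=\sum_j\xi_j,
\]
and let $\La[m]=\La[m](u,\dots,u)$. With $\Omega=\sum_j\xi_j|\xi_j|$ we have $\pa_x\La[m]=i\La[\sigma m]$ and
\begin{equation}\label{dtLa}
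\pa_t\La[m]=-i\La[\Omega m]-\sum_j\La[m](u,\dots,(u^3)_x,\dots,u),
\end{equation}
where $(u^3)_x$ is in the $j$th slot. We call $m$ \emph{balanced} if $m\in C_c^\infty((\R\setminus0)^n)$.

Let $\W$ be the algebra of Fourier transforms of finite measures, with the total variation norm. It contains $C_c^\infty$ and $|\xi|\beta_k(\xi)$, and composition with a linear map does not increase the norm. If $m\in\W$, then $\La[m](f_1,\dots,f_n)$ is an integral of products $f_1^{h_1}\cdots f_n^{h_n}$ against a measure of mass $\norm m_\W$. All our product estimates are uniform in translations of the factors, so they apply to such forms.

Let $k_0\ge10$ be a large absolute constant, also fixed in Section 5. We define
\begin{gather*}
a_k=\norm{v_k(t_0)}_{L^2_x}^2,\qquad M_k=\sup_{t\in I}\norm{v_k(t)}_{L^2_x}^2,\qquad B_k=\la_k\sup_h\norm{v_k\,u_{\le k-k_0}^h}_{L^2}^2,\\
S_k=\norm{v_k}_{L^6}^6+\la_k^{-1}\max_{|l-k|\le k_0}\sup_h\norm{\pa_x(v_k\overline{v_l^h})}_{L^2}^2,\qquad N_k=M_k+B_k+S_k .
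\end{gather*}
Bernstein's inequality gives $N_k\les(1+|I|\la_k^2)M_k$, so $N_k$ is a bounded sequence. The envelope of a nonnegative sequence $X_k$ is
\[
\wt X_k=\sup_l\kappa(k,l)X_l,\qquad
\kappa(k,l)=\begin{cases}(\la_l/\la_k)^A,&l\le k,\\ (\la_k/\la_l)^{1/2},&l\ge k.\end{cases}
\]
Note that $\kappa(k,l)\wt X_l\le\wt X_k$. Given $0<\eta\le1$, let $n_\eta=\lceil1/\eta\rceil$ and
\[
\mathcal T_k=\{t\in I:\ \norm{u_{\le k+n_\eta}(t)}_{L^\infty_x}>\eta\la_k^{1/2}\}.
\]
Let $\tau_k$ be the least number of intervals of length $\la_k^{-2}$ needed to cover $\mathcal T_k$.

The scaling \eqref{scaling} with $\la=\la_j$ only shifts the index in these quantities. We therefore work mostly at frequency $\la_0=1$, and we write $N=\wt N_0$. We call $v_j$ and $\overline{v_j}$ \emph{unit pieces}, and $u_{\le j}$ \emph{low pieces}. When these words are used, $j$ ranges over a finite set that does not depend on $u$, and constants may depend on this set. The same convention applies to $\max_j$. Since $\wt N_j\les_j N$, an estimate in terms of $N$ proved at the index $0$ holds at every fixed index.

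In Sections 3--5, $I'\subset I$ is a finite union of compact intervals such that
\begin{equation}\label{small}
\text{every piece under consideration is $O(\eta)$ in $L^\infty(I')$.}
\end{equation}
By Bernstein's inequality we may always take $I'=I$ and $\eta=1$.

\section{Multilinear Estimates}

We say that $v_k$ or $u_k$ is \emph{transversal} to $v_l$, $u_l$ and $u_{\le l}$ if $l\le k-3$.

\begin{lemma}\label{lprod}
(a) If $l\le k-3$ and $f$ is a translate of $v_l$ or of $u_{\le l}$, then $\norm{v_kf}_{L^2}^2\les\la_k^{-1}N_k$, uniformly in $k$ and $l$.

(b) If $f_1,f_2,f_3$ are translates of pieces and $f_1$ is a unit piece, then
\[
\norm{f_1f_2f_3}_{L^2(I')}^2\les\eta^2N+\max_j\norm{v_j}_{L^6}^6\les N .
\]

(c) Fix $j$ and $n_*$. Uniformly in $n\ge n_*$,
\[
\norm{P_{\le j}(u^3-u_{\le n}^3)}_{L^2}^2\les\la_n^{-1/2}N .
\]
In particular $\norm{P_j(u^3)}_{L^2}^2\les N$.
\end{lemma}

\begin{proof}
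(a) If $l<k-k_0$, then $f$ is the convolution of $u_{\le k-k_0}$ with a kernel of bounded $L^1$ norm, and we use $B_k$. If $k-k_0\le l\le k-3$, the spectrum of $v_k\overline{v_l^h}$ lies in $\{\xi\ges\la_k\}$, and we use $S_k$. In this range $u_{\le l}$ is the sum of $u_{\le k-k_0}$ and at most $k_0$ functions $u_j$.

(b) Write each low piece as a sum of unit pieces and a low piece transversal to $f_1$. If a term contains such a low piece, use (a) and put the third factor in $L^\infty$. Otherwise use H\"older's inequality in $L^6$.

(c) We have
\[
u^3-u_{\le n}^3=\sum_{l>n}u_l\,(u_{\le l}^2+u_{\le l}u_{\le l-1}+u_{\le l-1}^2).
\]
The terms with $\la_l\le100\la_j$ are covered by (b). In the others, split the last two factors into $u_{\le l-3}$ and functions $u_i$ with $l-2\le i\le l$. A product with no factor $u_{\le l-3}$ has frequency at least $\la_l/2$, so it is annihilated by $P_{\le j}$. For the remaining products we use Bernstein's inequality from $L^1_x$ to $L^2_x$, part (a), and the mass bound for the third factor. This gives $\la_l^{-1/2}N_l^{1/2}\les\la_l^{-1/4}N^{1/2}$, and we sum in $l$. For the last assertion choose $n$ so that $P_j(u_{\le n}^3)=0$.
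\end{proof}

Let $n_0$ be the least integer with $\la_{n_0-1}\ge100$. On $\R^4$ let
\[
\Theta(\xi)=\sum_{\max j_i-\min j_i<n_0}\ \prod_{i=1}^4\chi_{j_i}(|\xi_i|).
\]
This function is even and symmetric, and it vanishes unless $\max|\xi_i|\le200\min|\xi_i|$.

\begin{lemma}\label{lquart}
Let $m\in\W(\R^4)$ be supported in $\{|\sigma|\le3\delta,\ \max|\xi_i|\ge L\}$, where $L\ge1/4$. Then
\[
\norm{\La[m(1-\Theta)]}_{L^1}\les L^{-1/2}\norm m_\W N .
\]
\end{lemma}

\begin{proof}
Write $u^{\otimes4}=\sum_l(u_{\le l}^{\otimes4}-u_{\le l-1}^{\otimes4})$. Only those $l$ with $\la_{l+1}\ge L$ contribute, and for them $|\sigma|\le\la_l/100$. Expand each factor into $z=u_{\le l-n_0}$, whose frequency is at most $\la_l/100$, and functions $u_j$ with $l-n_0<j\le l$. Every term contains $u_l$. The terms without $z$ add up to $\La[m\Theta]$.

We claim that every other nonzero term splits into two transversal pairs. Three factors $z$ are incompatible with $|\sigma|\le\la_l/100$. If there are two, both remaining factors have frequency at least $\la_l/2$, and we pair each with one $z$. Suppose there is one, and let $l\ge l_2\ge l_3$ be the other indices. Then $\la_{l_2}\ge\la_l/3$. Also $l_3\le l-3$, since three numbers with moduli in $[0.99\la_l,1.01\la_l]$ have a sum of modulus at least $0.97\la_l$. We pair $u_l$ with $u_{l_3}$, and $u_{l_2}$ with $z$.

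By Lemma \ref{lprod}(a), the index $l$ contributes at most
\[
C\norm m_\W\la_l^{-1}\max_{l-n_0<j\le l}N_j\les\norm m_\W\la_l^{-1/2}N .
\]
Summing in $l$ completes the proof.
\end{proof}

\begin{lemma}\label{lsext}
Let $m$ be a balanced symmetric symbol on $\R^6$ that vanishes at $(\xi,\xi,\xi,-\xi,-\xi,-\xi)$ for all $\xi>0$. Then $\La[m]=\pa_x\La[m']+f$, where $m'$ is balanced and
\[
\norm{\La[m']}_{L^1}\les N,\qquad\norm f_{L^1(I')}\les\eta N .
\]
\end{lemma}

\begin{proof}
Expand into unit pieces. If a term contains a transversal pair, put the pair in $L^2$, three factors in $L^6$ and one in $L^\infty$. This gives $O(\eta N)$.

In the other terms the six frequencies have almost the same modulus. Unless exactly three are positive, $\sigma$ does not vanish on the support. Then the term is the derivative of a balanced sextic form, which is $O(N)$ in $L^1$ by H\"older's inequality.

There remains, up to permutation, the orthant $\xi_1,\xi_2,\xi_3>0>\xi_4,\xi_5,\xi_6$. There $m$ vanishes on the line defined by the equations $\xi_i+\xi_j=0$, $i\le3<j$. By Taylor's formula, $m=\sum_{i\le3<j}(\xi_i+\xi_j)m_{ij}$ with $m_{ij}\in C_c^\infty$. The factor $\xi_i+\xi_j$ produces an expression $\pa_x(v_k^h\overline{v_l^{h'}})$ with $|k-l|\le2$. It is $O(N^{1/2})$ in $L^2$, and we conclude as in the first case.
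\end{proof}

\section{Energy Estimates}

In this section we derive approximate local conservation laws for frequency localized densities. We begin with a division lemma.

\begin{lemma}\label{ldiv}
Let $G$ be a real, symmetric, odd, balanced symbol on $\R^4$. Then $G=\sigma r+\Omega b$, where $r$ and $b$ are real, symmetric, even and balanced. At the points $(\xi,\xi,-\xi,-\xi)$ with $\xi>0$ we have $r+2\xi b=\pa_1G$.
\end{lemma}

\begin{proof}
Restrict to $\sigma=0$. If $\xi_1,\xi_2,\xi_3$ have the same sign, then $|\Omega|=2(\xi_1\xi_2+\xi_2\xi_3+\xi_3\xi_1)\neq0$. If $\xi_1,\xi_2>0>\xi_3,\xi_4$, then $\Omega=2(\xi_1+\xi_3)(\xi_1+\xi_4)$. Being symmetric and odd, $G$ vanishes at all points $(\xi,-\xi,\zeta,-\zeta)$ and their permutations, hence on the zero set of each factor. So $G/\Omega$ is smooth on $\sigma=0$. Extend it to a balanced symbol $b$, which we may take symmetric and even, and put $r=(G-\Omega b)/\sigma$. The last assertion follows by differentiating in $\xi_1$.
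\end{proof}

We call $g\in\W(\R^4)$ \emph{admissible} if it is real, symmetric and odd, is supported in
\[
\{|\sigma|\le3\delta,\quad\max|\xi_i|\ge1/3,\quad\min|\xi_i|\le2\},
\]
and is smooth where $\max|\xi_i|<300\min|\xi_i|$. We call it \emph{regular} if in addition it is smooth on $\R^4$ and $\nabla g\in\W$.

\begin{proposition}\label{pnf}
(a) If $g$ is admissible, there are balanced symbols $b,r$ such that
\[
-i\La[g]=\pa_t\La[b]-\pa_x\La[r]+f,\qquad\norm f_{L^1}\les N .
\]

(b) If $g$ is regular and $\ep>0$, there is a decomposition, independent of $I'$ and $\eta$,
\[
-i\La[g]=\pa_t(\La[b]+b')-\pa_x(\La[r]+r')+f,
\]
such that
\[
\norm{b'}_{L^1}+\norm{r'}_{L^1}\le C_\ep N,\qquad\norm f_{L^1(I')}\le(\ep+C_\ep\eta)N .
\]
Here $b,r$ are balanced and symmetric, and $r+2\xi b=\pa_1g$ at $(\xi,\xi,-\xi,-\xi)$ for $1/2\le\xi\le2$. The functions $b',r'$ are finite sums of forms with symbols in $\W$, each acting on at least four pieces, two of which are unit pieces.

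In both cases all terms may be taken real.
\end{proposition}

\begin{proof}
(a) Lemma \ref{lquart} applies to $g(1-\Theta)$. The symbol $g\Theta$ is balanced, so Lemma \ref{ldiv} and \eqref{dtLa} give
\begin{equation}\label{nf}
-i\La[g\Theta]=\pa_t\La[b]-\pa_x\La[r]+4\La[b]((u^3)_x,u,u,u).
\end{equation}
The last term is $O(N)$ in $L^1$ by Lemma \ref{lprod}(b) and (c).

(b) We choose large integers $n\ll n'\ll n''$, in this order. Split each of the four factors as $u_{\le-n}+(u_{\le n}-u_{\le-n})+(u-u_{\le n})$. Terms with three or four factors $u_{\le-n}$ vanish. In a term containing $u-u_{\le n}$ we have $\Theta=0$, because $\min|\xi_i|\le2$. Such terms are $O(\la_n^{-1/2}N)$ in $L^1$ by Lemma \ref{lquart}. We divide the remaining terms into three cases.

{\bf Case 1.} Two factors are $u_{\le-n}$, say the first two. Use the coordinates $(\xi_1,\xi_2,\xi_3,\sigma)$, and note that $g$ vanishes when $\xi_1=\xi_2=\sigma=0$. Then $g=\xi_1r_1+\xi_2r_2+\sigma r_0$, where
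\[
r_i=\int_0^1(\pa_ig)(\theta\xi_1,\theta\xi_2,\xi_3,\sigma)\,d\theta\quad(i=1,2),\qquad r_0=\frac{g(0,0,\xi_3,\sigma)}{\sigma}.
\]
These symbols belong to $\W$ because $\nabla g\in\W$. After multiplication by $\beta_{-n}(\xi_1)\beta_{-n}(\xi_2)$ they are supported where $|\sigma|\le3\delta$, $\max|\xi_i|\ge1/4$ and $\Theta=0$. Since $\norm{\xi\beta_{-n}}_\W\les\la_{-n}$, Lemma \ref{lquart} shows that the first two terms are $O(\la_{-n}N)$ in $L^1$. The third is the derivative of a form that is $O(N)$ in $L^1$, and we include this form in $r'$. We now fix $n$ so that all the errors found so far are at most $\ep N/2$.

If exactly one factor is $u_{\le-n}$, we split it further as $u_{\le-n'}+(u_{\le-n}-u_{\le-n'})$.

{\bf Case 2.} The first factor is $z=u_{\le-n'}$ and the other three are $u_{\le n}-u_{\le-n}$. Let $g_1$ be the product of $g$ with these cutoffs. When $\xi_1=\sigma=0$ we have $|\Omega|\ge2\la_{-n}^2$ on its support. So for large $n'$, $\Omega$ does not vanish on the support of $\beta_{-n'}(\sigma)g_1$, and we can write
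\[
g_1=\sigma\,\frac{(1-\beta_{-n'}(\sigma))g_1}{\sigma}+\Omega\, b_1,\qquad b_1=\frac{\beta_{-n'}(\sigma)g_1}{\Omega}.
\]
Both quotients are compactly supported, $C^1$ in $\xi_1$ and smooth in the other variables, so they belong to $\W$. By Lemma \ref{lquart} the corresponding forms are $O_\ep(N)$ in $L^1$. We include them in $r'$ and $b'$.

It remains to bound the sextic terms that \eqref{dtLa} produces from $b_1$. If $(u^3)_x$ is in one of the last three slots, we use Lemma \ref{lprod}(c) for that slot. The other three factors give $O_\ep(\eta N^{1/2})$ in $L^2(I')$, since $z$ is transversal to the others. If $(u^3)_x$ is in the first slot, write $P_{\le0}(u^3)=z^3+Y$, with $\norm Y_{L^2}\les_\ep N^{1/2}$. As in the proof of Lemma \ref{lquart}, the last three factors contain a transversal pair. For the term with $Y$, put the third of these factors in $L^\infty$. For the term with $z^3$, pair it with one $z$ and put $z^2$ in $L^\infty$. In all cases we obtain $O_\ep(\eta N)$ in $L^1(I')$.

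{\bf Case 3.} The remaining terms add up to $\La[g\Theta']$. Here $\Theta'$ is balanced, symmetric and even, and equals $1$ near the set where all $|\xi_i|\in[1/2,2]$. We use \eqref{nf} with $\Theta'$ in place of $\Theta$, which defines $b$ and $r$. It remains to treat $\La[b]((u^3)_x,u,u,u)$.

By Lemma \ref{lprod}(b) and (c), replacing $u^3$ by $u_{\le n''}^3$ costs at most $\ep N/2$ in $L^1$ if $n''$ is large. Now split $u_{\le n''}$ into $u_{\le-n''}$ and the rest. In a term containing $u_{\le-n''}$, this factor is transversal to the last three. We put one such pair in $L^2$, another of the last three factors in $L^\infty$, and use Lemma \ref{lprod}(b) for what is left. This gives $O_\ep(\eta N)$ in $L^1(I')$. The other terms add up to $i\La[m]$, where $m$ is a balanced sextic symbol that is symmetric and odd. Such a symbol vanishes at $(\xi,\xi,\xi,-\xi,-\xi,-\xi)$. So Lemma \ref{lsext} applies, and we include its flux term in $r'$.
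\end{proof}

We apply this to two families of densities. First let $v=v_0$, $\chi=\chi_0$, and
\[
\rho=|v|^2,\qquad p=\operatorname{Im}(\bar vv_x),\qquad K=2|v_x|^2-\tfrac12\rho_{xx}.
\]
The linear part of the equation for $v$ is $v_t=iv_{xx}$. Therefore
\begin{equation}\label{dyadic}
\rho_t+2p_x=-i\La[g_\rho],\qquad p_t+K_x=-i\La[g_p].
\end{equation}
Both symbols have the form $\frac14\sum_{j=1}^4G(\xi_j,\sigma)$, where $G$ is odd on $\R^2$ and
\begin{equation}\label{Gdef}
G(\zeta,\sigma)=(\sigma-\zeta)\,q\,\chi(\zeta)\chi(\zeta-\sigma)\quad\text{for }\zeta>0 .
\end{equation}
Here $q=1$ for $\rho$ and $q=\zeta-\sigma/2$ for $p$. Both symbols are regular.

Next let $w=u_{\le0}$. It solves
\[
w_t+\mu_x=\mathcal N_x,\qquad\mu=Dw+w^3,\qquad\mathcal N=w^3-P_{\le0}(u^3),
\]
and $\norm{\mathcal N}_{L^2}^2\les N$ by Lemma \ref{lprod}(c). Let $\mathcal C=\La[\gamma]$ be the bilinear form with symbol
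\[
\gamma(\xi_1,\xi_2)=\frac{2|\xi_1\xi_2|}{|\xi_1|+|\xi_2|}1_{\xi_1\xi_2>0}=|\xi_1|+|\xi_2|-2\int_0^1|\theta\xi_1-(1-\theta)\xi_2|\,d\theta .
\]
The second formula shows that on bounded sets $\gamma$ agrees with an element of $\W$. We define
\begin{equation}\label{dens}
\begin{aligned}
\varrho&=w^2,&\mathsf j&=2wDw-\mathcal C(w,w)+\tfrac32w^4,\\
e&=\tfrac12wDw+\tfrac14w^4,\quad&\mathsf k&=\tfrac12\mu^2+\tfrac12wD\mu-\tfrac12\mathcal C(w,\mu).
\end{aligned}
\end{equation}
Comparing symbols, we find $fDg_x-g_xDf=\pa_x(fDg-\mathcal C(f,g))$. Also $e_t=\mu w_t+\frac12(wDw_t-w_tDw)$. Hence
\begin{equation}\label{lowlaws}
\varrho_t+\mathsf j_x=2w\mathcal N_x,\qquad e_t+\mathsf k_x=\tfrac12(\mathcal N_xDw+wD\mathcal N_x)+w^3\mathcal N_x .
\end{equation}

Fix an even Schwartz function $\psi\ge0$ with $\int\psi=1$ and $\widehat\psi$ supported in $[-\delta,\delta]$. After convolution with $\psi$, the quartic terms on the right of \eqref{lowlaws} become $-i\La[g_\varrho]$ and $-i\La[g_e]$. With $\zeta=\xi_1+\xi_2+\xi_3$, these symbols are the symmetrizations of
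\[
q\,\widehat\psi(\sigma)\beta_0(\xi_4)\,\zeta\,[\beta_0(\zeta)-\beta_0(\xi_1)\beta_0(\xi_2)\beta_0(\xi_3)],
\]
where $q=2$ and $q=\frac12(|\xi_4|+|\zeta|)$ respectively. The bracket vanishes if $\max|\xi_i|\le1/3$. Thus $g_\varrho$ is regular. The symbol $g_e$ is admissible: on its support, $\max|\xi_i|<300\min|\xi_i|$ forces $|\xi_4|>\delta\ge|\sigma|$, so that $\xi_4\ne0$ and $\zeta\ne0$.

\begin{corollary}\label{clow}
There are balanced quartic symbols $b_\varrho,r_\varrho,b_e,r_e$ such that
\[
\varrho^\#=\psi*\varrho-\La[b_\varrho],\quad\mathsf j^\#=\psi*\mathsf j+\La[r_\varrho],\quad e^\#=\psi*e-\La[b_e],\quad\mathsf k^\#=\psi*\mathsf k+\La[r_e]
\]
satisfy $\norm{\varrho^\#_t+\mathsf j^\#_x}_{L^1}+\norm{e^\#_t+\mathsf k^\#_x}_{L^1}\les N$. Consequently, for $n\in\Z$ and $t\in I$,
\begin{equation}\label{almost}
\big|\norm{u_{\le n}(t)}_{L^2_x}^2-\norm{u_{\le n}(t_0)}_{L^2_x}^2\big|+\la_n^{-1}\big|E(u_{\le n}(t))-E(u_{\le n}(t_0))\big|\les\wt N_n .
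\end{equation}
\end{corollary}

\begin{proof}
By Proposition \ref{pnf}(a), the first assertion reduces to $\norm{\psi*(w^3\mathcal N_x)}_{L^1}\les N$. Let $z$ be a low piece with frequency at most $\delta/2$. By Lemma \ref{lprod}(b), $\norm{(w^3-z^3)\mathcal N_x}_{L^1}\les N$. In $\psi*(z^2\cdot z\mathcal N_x)$ we may restrict $z\mathcal N_x$ by a smooth cutoff to frequencies $|\sigma|\le3\delta$. The resulting quartic symbol is supported where $\max|\xi_i|\ge1/3$ and $\Theta=0$. So Lemma \ref{lquart} applies, and we put $z^2$ in $L^\infty$.

A balanced quartic form is $O(\max_jM_j)=O(N)$ in $L^1_x$. Integration in $x$ and $t$ now gives \eqref{almost} for $n=0$, and scaling gives the general case.
\end{proof}

\section{Small Amplitude Estimates}

In this section we prove the first estimate in \eqref{scheme}.

\begin{proposition}\label{psmall}
There is $\eta=\eta(M,A)>0$ such that $\wt N_k\les\wt a_k+\wt\tau_k$ for all $k\in\Z$.
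\end{proposition}

\begin{proof}
It suffices to prove
\begin{equation}\label{goal}
N_0\le C(\wt a_0+\tau_0)+\tfrac12N .
\end{equation}
Indeed, scaling then gives $N_l\le C(\wt a_l+\tau_l)+\frac12\wt N_l$ for all $l$. We multiply by $\kappa(k,l)$, take the supremum in $l$, and use that $\wt N_k<\infty$.

Remove from $I$ a family of $\tau_0$ unit intervals covering $\mathcal T_0$, and let $I'$ be the closure of what is left. It has at most $\tau_0+1$ components, and \eqref{small} holds when $\eta$ is small. The times in $I\setminus I'$ contribute $O(\tau_0)$ to each space-time integral in $B_j$ and $S_j$.

Call a quantity $X$ \emph{acceptable} if for every $\ep>0$ there is $C_\ep$ such that
\[
X\le C_\ep(\wt a_0+\tau_0)+\ep N
\]
whenever $\eta$ is small enough in terms of $\ep$. For example $\eta N$ is acceptable. We will show that $M_0$, $S_0$ and $B_0$ are acceptable, which gives \eqref{goal}. Below, $\mathcal R$ denotes any quantity bounded by $C\ep N+C_\ep X$, where $X$ is acceptable and $C$ does not depend on $\ep$. A quantity that is $\mathcal R$ for every $\ep$ is acceptable.

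Given $\ep$, apply Proposition \ref{pnf}(b) to \eqref{dyadic}. We obtain
\begin{equation}\label{corr}
\rho^\#_t+J^\#_x=f_\rho,\qquad p^\#_t+K^\#_x=f_p,
\end{equation}
where
\begin{align*}
\rho^\#&=\rho-\La[b_\rho]-b'_\rho,&J^\#&=2p+\La[r_\rho]+r'_\rho,\\
p^\#&=p-\La[b_p]-b'_p,&K^\#&=K+\La[r_p]+r'_p .
\end{align*}
On $I'$ the corrections to the densities are $O_\ep(\eta^2\max_jM_j)$ in $L^1_x$, and all densities and fluxes are $O_\ep(\eta^2)$ in $L^\infty$. The same holds with $v_0$ replaced by a translate of any fixed $v_l$.

{\bf Step 1.} \emph{Each $M_l$ is acceptable.} If $\tau_0\ge1$, then $M_l\le M\tau_0$. If $\tau_0=0$, then $I'=I$, and integration of the first identity in \eqref{corr} gives $M_l\le a_l+\mathcal R$.

{\bf Step 2.} \emph{The interaction identity.} If $\pa_t\rho_i+\pa_xJ_i=f_i$ for $i=1,2$, then
\begin{equation}\label{divcurl}
\frac d{dt}\iint_{x>y}\rho_1(x)\rho_2(y)=\int(J_1\rho_2-\rho_1J_2)\,dx+\iint_{x>y}\big(f_1(x)\rho_2(y)+\rho_1(x)f_2(y)\big).
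\end{equation}
We will integrate this over $I'$, for densities corrected by Proposition \ref{pnf}(b), one of which is $\rho^\#$ or $p^\#$. The boundary terms are at most $C_\ep(\tau_0+\max_jM_j)$. The source terms are at most $(\ep+C_\ep\eta)(C+C_\ep\eta)N$. Terms containing some $b'$ or $r'$ are $O_\ep(\eta N)$, by H\"older's inequality in $L^1\times L^\infty$. So all these terms are $\mathcal R$.

Let $\underline v=v_l^h$ with $l$ fixed, and underline its densities. Subtract \eqref{divcurl} for the pair $(\rho^\#,\underline p^\#)$ from \eqref{divcurl} for the pair $(p^\#,\underline\rho^\#)$. The quartic terms are
\[
\int\big(K\underline\rho+\rho\underline K-4p\underline p\big)\,dx=2\int|\pa_x(v\overline{\underline v})|^2dx .
\]
The terms of degree eight are $O_\ep(\eta^2N)$. Hence, uniformly in $h$,
\begin{equation}\label{morawetz}
2\norm{\pa_x(v\overline{\underline v})}_{L^2(I')}^2+\int_{I'}\!\int Q\,dxdt=\mathcal R ,
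\end{equation}
where $Q$ is a sum of products of one of the quadratic densities with a balanced quartic form.

{\bf Step 3.} \emph{Each $\norm{v_l}_{L^6}^6$ is acceptable.} It suffices to treat $l=0$. For $\underline v=v$ we have
\[
Q=2\big(\rho\La[r_p]-K\La[b_\rho]-p\La[r_\rho]+2p\La[b_p]\big).
\]
We compute the mean of $Q$ on the plane wave $e^{i\xi x}+e^{-i\xi x}$, $\xi>0$. There $\rho$, $p$ and $K$ are the constants $\chi^2$, $\xi\chi^2$ and $2\xi^2\chi^2$, where $\chi=\chi(\xi)$. The mean of a symmetric quartic form is six times its symbol at $(\xi,\xi,-\xi,-\xi)$. At that point, Proposition \ref{pnf}(b) shows that the mean of $Q$ is
\[
12\chi^2\big[(r_p+2\xi b_p)-\xi(r_\rho+2\xi b_\rho)\big]=12\chi^2\,(\pa_1g_p-\xi\,\pa_1g_\rho).
\]
The symbol $g_p-\xi g_\rho$ corresponds to $q=\zeta-\sigma/2-\xi$ in \eqref{Gdef}. For this choice $\pa_\zeta G(\xi,0)=-\xi\chi^2$ and $\pa_\sigma G(\pm\xi,0)=\xi\chi^2/2$. Therefore $\pa_1g_p-\xi\pa_1g_\rho=\xi\chi^2/4$, and the mean of $Q$ is $3\xi\chi^4=3\xi\varphi^{12}$. Its sign comes from the defocusing nonlinearity.

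Let $\Psi$ be the multiplier with symbol $(3|\xi|/20)^{1/6}\varphi(|\xi|)^2$. Then $(\Psi u)^6$ has the same mean as $Q$ on every plane wave. So the symmetric symbol of $Q-(\Psi u)^6$ satisfies the hypothesis of Lemma \ref{lsext}, and \eqref{morawetz} gives $\norm{\Psi u}_{L^6(I')}^6\le\mathcal R$. Since $\chi=\varphi^3$, the function $v$ is obtained from $\Psi u$ by a $C_c^\infty$ multiplier. This proves the claim.

{\bf Step 4.} \emph{$S_0$ is acceptable.} For general $\underline v$, H\"older's inequality bounds the integral of $Q$ by $C_\ep\max_j\norm{v_j}_{L^6}^6$. Now use \eqref{morawetz} and Step 3.

{\bf Step 5.} \emph{$B_0$ is acceptable.} Let $\la=\la_{-k_0}$, $z=u_{\le-k_0}$, $\psi_\la=\la\psi(\la\,\cdot)$ and $Z=\psi_\la*z^2\ge0$. Put
\[
Y=\sup_h\int_{I'}\!\int\rho Z^h,\qquad B'=\sup_h\int_{I'}\!\int\rho\,(z^2)^h .
\]
As $z$ has frequency $O(\la)$, we have $z^2\les\la\langle\la\,\cdot\rangle^{-2}*z^2\les\la\langle\la\,\cdot\rangle^{-2}*Z$. Thus $B'\le C_1Y$, with $C_1$ independent of $k_0$.

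Rescale the first identity in \eqref{lowlaws} to frequency $\la$, convolve with $\psi_\la$, and apply Proposition \ref{pnf}(b) to $g_\varrho$. This gives a corrected density with quadratic part $Z$. The quadratic part of its flux is $\mathsf j_2=\psi_\la*(2zDz-\mathcal C(z,z))$. It is a form in $(z,z)$ whose symbol has $\W$ norm at most $C_2\la$, with $C_2$ independent of $k_0$.

Apply \eqref{divcurl} to $\rho^\#$ and a translate of this density. Every term of degree six or more that was not treated in Step 2 contains at least two unit pieces. So it is $\mathcal R$, by Lemma \ref{lprod}(b) and Step 3. We conclude that
\[
2\int_{I'}\!\int pZ^h=\int_{I'}\!\int\rho\,\mathsf j_2^h+\mathcal R\le C_1C_2\la Y+\mathcal R .
\]
Now $p=\rho+\operatorname{Re}(\bar v\,(D-1)v)$, and $\widehat v$ is supported in $[1-\delta,1+\delta]$. Hence $(D-1)v$ is the convolution of $v$ with a kernel of $L^1$ norm at most $C_3\delta$, where $C_3$ is absolute. By the Cauchy-Schwarz inequality, $p-\rho$ contributes at most $C_3\delta Y$ to $\iint pZ^h$. Taking the supremum in $h$, we find
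\[
2Y\le(2C_3\delta+C_1C_2\la_{-k_0})Y+\mathcal R .
\]
We fix $\delta$ so that $C_3\delta\le1/4$, and then $k_0$ so that $C_1C_2\la_{-k_0}\le1/2$. Then $Y$ is acceptable, and so is $B_0\le C_1Y+C\tau_0$.
\end{proof}

From now on $\eta$ is fixed as in Proposition \ref{psmall}.

\section{A Monotonicity Formula}

In this section we prove the second estimate in \eqref{scheme}.

\begin{proposition}\label{pconc}
If $k<n-n_\eta$, then $\tau_k\les(\la_n/\la_k)^2(1+\wt N_n)$.
\end{proposition}

By scaling we take $n=0$, and we use the notation \eqref{dens} for $w=u_{\le0}$. Let $\Pi(x)=(1+x^2)^{-1}$ and $\Pi_R=\Pi(\cdot/R)$. We define
\begin{gather*}
Z(x,y)=Dw(x)\,w(y)-w(x)\,Dw(y),\\
\mathcal D_R=\iint\Pi_R(x-y)\big[Z(x,y)^2+w(x)^6w(y)^2\big]\,dxdy .
\end{gather*}
The quantity $\mathcal D_R$ increases with $R$. The next lemma is a local version of the inequalities in \cite{Tao,KimKwon}.

\begin{lemma}\label{ltao}
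There are $c,C>0$ such that for all $R>0$,
\[
\iint\Pi_R(x-y)\big[\mathsf k(x)\varrho(y)-e(x)\mathsf j(y)\big]\,dxdy\ge c\,\mathcal D_R-CR^{-2}.
\]
\end{lemma}

\begin{proof}
We will only use that $w\in H^\infty$ is real and has mass at most $M$. So by scaling we may take $R=2$. Let $\langle\cdot,\cdot\rangle$ and $\norm\cdot$ denote the inner product and the norm of $L^2(\Pi\,dx)$. Assume $w\ne0$, and put
\[
\mathsf M=\norm w^2,\quad\mathsf A=\langle Dw,w\rangle,\quad\mathsf B=\langle w^3,w\rangle,\quad X=Dw-\frac{\mathsf A}{\mathsf M}w,\quad Y=w^3-\frac{\mathsf B}{\mathsf M}w .
\]
We claim that
\begin{equation}\label{window}
\mathcal F:=\int\Pi\mathsf k\int\Pi\varrho-\int\Pi e\int\Pi\mathsf j\ge c\,\mathsf M\big(\norm X^2+\norm{w^3}^2\big)-C\mathsf M .
\end{equation}
Note that $2\mathsf M\norm X^2=\iint\Pi(x)\Pi(y)Z^2$ and $\Pi*\Pi=\frac\pi2\Pi_2$. The lemma therefore follows by applying \eqref{window} to $w^h$ and integrating in $h$.

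We have $\int\Pi e=\frac12\mathsf A+\frac14\mathsf B$ and
\[
\int\Pi\mathsf k=\norm{Dw}^2+\tfrac32\langle Dw,w^3\rangle+\tfrac12\norm{w^3}^2+\mathsf r_1,\qquad\int\Pi\mathsf j=2\mathsf A+\tfrac32\mathsf B-\mathsf r_2,
\]
where $\mathsf r_1=\frac12\int\Pi\,(wD\mu-\mu Dw-\mathcal C(w,\mu))$ and $\mathsf r_2=\int\Pi\,\mathcal C(w,w)$. Since $X$ and $Y$ are orthogonal to $w$, expansion gives
\[
\mathcal F=\mathsf M\big(\norm X^2+\tfrac54\langle X,Y\rangle+\tfrac12\norm Y^2\big)+\tfrac18\mathsf B^2+\tfrac14\mathsf M\langle Dw,w^3\rangle+\mathsf M\mathsf r_1+(\tfrac12\mathsf A+\tfrac14\mathsf B)\mathsf r_2 .
\]
The quadratic form in $X,Y$ is positive definite, because $25/16<2$. Moreover $\mathsf M\norm Y^2+\mathsf B^2=\mathsf M\norm{w^3}^2$. So \eqref{window} follows if each of the last three terms is bounded below by $-C\mathsf M(1+\norm X+\norm{w^3})$.

The C\'ordoba-C\'ordoba inequality \cite{CC} states that $\Phi'(w)Dw\ge D\Phi(w)$ for convex $\Phi$. Also $D\Pi=(1-x^2)\Pi^2\ge-\Pi$. Hence $\langle Dw,w^3\rangle\ge-\mathsf B/4$, and $\mathsf B\le\mathsf M^{1/2}\norm{w^3}$.

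For the remainders we use $\widehat\Pi(\sigma)=\pi e^{-|\sigma|}$ and the following fact. If $\mathcal K$ is Lipschitz on $\R^2$ and $|\mathcal K|+|\pa_2\mathcal K|\les e^{-|\sigma|/4}$, then
\begin{equation}\label{schur}
\Big|\iint\mathcal K(\xi_1,\xi_2)\widehat w(\xi_1)\widehat f(\xi_2)\,d\xi_1d\xi_2\Big|\les\norm f .
\end{equation}
Indeed, $\int\mathcal K\widehat w\,d\xi_1$ is bounded in $H^1$ by Schur's test, while $\norm f\sim\norm{\widehat f\,}_{H^{-1}}$.

The symbol $|\xi_2|-|\xi_1|-\gamma$ in $\mathsf r_1$ is Lipschitz and $O(|\sigma|)$. By \eqref{schur}, the part $w^3$ of $\mu$ contributes $O(\norm{w^3})$. For the part $Dw$, symmetrization gives the symbol
\[
\tfrac12(|\xi_2|-|\xi_1|)^2-\tfrac12\gamma\,(|\xi_1|+|\xi_2|)=O(\sigma^2),
\]
so this part contributes $O(1)$. Thus $|\mathsf r_1|\les1+\norm{w^3}$.

On the support of $\gamma$ we have $|\xi_2|\le|\sigma|$. Applying \eqref{schur} with $\mathcal K=e^{-|\sigma|+|\xi_2|/2}\gamma$ gives $|\mathsf r_2|\les\norm{e^{-D/2}w}$. The operator $e^{-D/2}$ is bounded on $L^2(\Pi\,dx)$, since it is convolution with a Poisson kernel and $e^{-D/2}\Pi\les\Pi$. Therefore $|\mathsf B\mathsf r_2|\les\mathsf B\mathsf M^{1/2}\le\mathsf M\norm{w^3}$, and
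\[
|\mathsf A\mathsf r_2|\les\mathsf M\norm{e^{-D/2}(Dw-X)}\les\mathsf M(1+\norm X).
\]
This proves \eqref{window}.
\end{proof}

\begin{lemma}\label{lvar}
For every Lipschitz function $R:I\to[1,\infty)$,
\[
\int_I\frac{\mathcal D_{R(t)}(t)}{R(t)}\,dt\les1+N+\int_I\Big(\frac1{R^3}+\frac{\dot R^2}R\Big)dt .
\]
\end{lemma}

\begin{proof}
We use the densities of Corollary \ref{clow}. Since $w$ has bounded frequency, $\norm w_{L^\infty}\les1$. Each of $\varrho,e,\mathsf j,\mathsf k$ is then bounded pointwise by the convolution of $w^2$ with a fixed finite measure. In particular all densities and fluxes are $O(1)$ in $L^1_x$. Let
\[
V(t)=\iint\arctan\Big(\frac{x-y}{R(t)}\Big)e^\#(x)\varrho^\#(y)\,dxdy,
\]
so that $|V|\les1$. Put $H_R(x)=(x/R)\Pi_R(x)$. Up to a term that is $O(N)$ in $L^1(I)$,
\begin{align*}
\dot V={}&\frac1R\iint\Pi_R(x-y)\big[\mathsf k^\#(x)\varrho^\#(y)-e^\#(x)\mathsf j^\#(y)\big]\\
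&-\frac{\dot R}R\iint H_R(x-y)\,e^\#(x)\varrho^\#(y).
\end{align*}

Consider first the terms without quartic corrections. As $\psi$ is even, convolution with $\psi*\psi$ changes $\Pi_R$ and $H_R$ by $O(R^{-2})$ in $L^\infty$. So we may drop $\psi$ at the cost $O(R^{-3}+\dot R^2/R)$. Lemma \ref{ltao} applies to the first line. In the second line $H_R$ is odd, so we may replace $e(x)\varrho(y)$ by
\[
\tfrac14w(x)w(y)\big[Z(x,y)+w(x)^3w(y)\big].
\]
Since $|H_R|\le\Pi_R^{1/2}$, the integral is $O(\mathcal D_R^{1/2})$. These terms together are therefore at least
\[
\frac{c}{2R}\mathcal D_R-C\Big(\frac1{R^3}+\frac{\dot R^2}{R}\Big).
\]

In the second line, a term with a quartic correction is bounded by
\[
C\frac{|\dot R|}{R}\max_j\norm{v_j}_{L^4_x}^4\les\frac{|\dot R|}{R}\max_j\norm{v_j}_{L^6_x}^3\les\frac{\dot R^2}R+\max_j\norm{v_j}_{L^6_x}^6 ,
\]
and the last term has integral $O(N)$.

In the first line, the terms with a quartic correction are bounded by averages of
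\[
\int_I\int|v_j|^4\,(R^{-1}\Pi_R*|f|^2)\,dxdt,
\]
where $f$ is a translate of a unit piece or of a low piece transversal to $v_j$. For a unit piece, the inequalities of H\"older and Young give $O(N)$. For a low piece we have the pointwise bound
\[
(R^{-1}\Pi_R*f^2)^2\le MR^{-2}\,\Pi_R*f^2\le M\,\Pi*f^2 ,
\]
whose right side does not involve $R$. By the Cauchy-Schwarz inequality and Lemma \ref{lprod}(a), the integral is at most $C\norm{v_j}_{L^6}^3N^{1/2}\les N$. Integration of $\dot V$ over $I$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pconc}]
Put $\ell_0=\la_k^{-1}\ge1$. We measure the concentration of mass at length $\ell$ by
\[
Q_\ell(t)=\iint\Pi_\ell(x-y)\varrho(x)\varrho(y)\,dxdy ,
\]
and we need three of its properties.

First, there is $q=q(M,A)>0$ such that
\begin{equation}\label{Q1}
Q_\ell(t)\ge2q\qquad\text{for }t\in\mathcal T_k,\ \ell\ge\ell_0 .
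\end{equation}
Indeed, $u_{\le k+n_\eta}=P_{\le k+n_\eta}w$, and the kernel of this operator is $O(\la_k\Pi_{\ell_0})$. If $t\in\mathcal T_k$, the Cauchy-Schwarz inequality gives $\norm{\Pi_{\ell_0}*w^2}_{L^\infty_x}\ges1$. So some interval of length $\ell_0$ carries mass $\ges1$.

Second,
\begin{equation}\label{Q2}
Q_\ell(t)\ge q\quad\Longrightarrow\quad\mathcal D_\ell(t)\ges\ell^{-2}.
\end{equation}
Indeed, some interval of length $\ell$ then carries mass $\ges1$, and by H\"older's inequality the integral of $w^6$ over it is $\ges\ell^{-2}$.

Third,
\begin{equation}\label{Q3}
|\dot Q_\ell|\les\ell^{-1}\mathcal D_\ell^{1/2}+\ell^{-2}+\norm{\mathcal N}_{L^2_x}.
\end{equation}
To see this we use the first identity in \eqref{lowlaws}. The source gives the last term, and the flux gives $2\ell^{-1}\iint\Pi'((x-y)/\ell)\,\mathsf j(x)\varrho(y)$. Since $\Pi'$ is odd, the local part of $\mathsf j(x)\varrho(y)$ may be replaced by $w(x)w(y)[Z(x,y)+\frac32w(x)^3w(y)]$. As $|\Pi'|\les\Pi^{1/2}$, this gives the first term. Since $|\gamma|\le|\sigma|$, Schur's test shows that $\int\Pi'((x-y)/\ell)\,\mathcal C(w,w)(x)\,dx=O(\ell^{-1})$ for every $y$. This gives the second term.

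Let $\Gamma$ be a large constant and let $T=\Gamma^2\ell_0^2$. We may assume that $\mathcal T_k$ is not empty. Choose a maximal $2T$-separated subset $\{t_1,\dots,t_\nu\}$ of $\mathcal T_k$, so that $\tau_k\les\Gamma^2\nu$. Put $J_i=[t_i,t_i+T]$. Call $i$ \emph{good} if $J_i\subset I$ and $\int_{J_i}\norm{\mathcal N}_{L^2_x}dt\le c_1$, where $c_1>0$ is small in terms of $q$ and the constant in \eqref{Q3}. Since $\norm{\mathcal N}_{L^2}^2\les N$, at most $1+CTN$ indices are not good.

Let $i$ be good, and put $\mathcal I=\int_{J_i}\mathcal D_{\sqrt T}\,dt$ and $\theta=c_2/(1+\mathcal I)$, with $c_2>0$ small. For $\ell_0\le\ell\le\Gamma\ell_0$ and $t=t_i+\theta\ell^2$, the estimate \eqref{Q3} gives
\[
|Q_\ell(t)-Q_\ell(t_i)|\le C\big((\theta\mathcal I)^{1/2}+\theta+c_1\big)\le q .
\]
By \eqref{Q1} and \eqref{Q2}, $\mathcal D_{\sqrt T}(t)\ge\mathcal D_\ell(t)\ges\theta/(t-t_i)$. Integration over $\theta\ell_0^2\le t-t_i\le\theta T$ gives $\mathcal I\ges\theta\log\Gamma$. Hence, for large $\Gamma$,
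\begin{equation}\label{gain}
\int_{J_i}\mathcal D_{\sqrt T}\,dt\ges\sqrt{\log\Gamma}.
\end{equation}

Now apply Lemma \ref{lvar} with
\[
R(t)=\big(T+\min_i|t-t_i|\big)^{1/2}.
\]
Then $\dot R^2/R\le R^{-3}$ and $\int R^{-3}dt\le4\nu T^{-1/2}$, while $\sqrt T\le R\le\sqrt{2T}$ on each $J_i$. If $\nu'$ is the number of good indices, \eqref{gain} yields
\[
\nu'\sqrt{\log\Gamma}\les\sqrt T\,(1+N)+\nu\les\nu'+T(1+N).
\]
The implicit constants do not depend on $\Gamma$. Fixing $\Gamma$ large, we get $\nu'\les T(1+N)$. Thus $\nu\les T(1+N)$, and $\tau_k\les\la_k^{-2}(1+N)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We first combine Propositions \ref{psmall} and \ref{pconc}. If $L>n_\eta$ and $l\le n-L$, then $\kappa(n,l)\tau_l\les\la_{-L}^2(1+\wt N_n)$, because $A\ge4$. For all sufficiently large $L$ the term containing $\wt N_n$ can be absorbed, and we obtain
\begin{equation}\label{barrier}
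\wt N_n\les\wt a_n+\la_{-L}^2+\sup_{l>n-L}\kappa(n,l)\tau_l ,
\end{equation}
with a constant independent of $L$ and $n$.

Let
\[
G_n(t)=\norm{\phi}_{L^2_x}^2-\norm{u_{\le n}(t)}_{L^2_x}^2
\]
be the mass above frequency $\la_n$. It takes values in $[0,M]$, is continuous in $t$, and is nonincreasing in $n$. There are an integer $c_0>n_\eta$ and a number $\ep_0>0$ such that
\begin{equation}\label{quantum}
t\in\mathcal T_k\quad\Longrightarrow\quad G_{k-c_0}(t)-G_{k+c_0}(t)\ge3\ep_0 .
\end{equation}
Indeed, for large $c_0$ the frequencies below $\la_{k-c_0+1}$ contribute at most $\eta\la_k^{1/2}/2$ to the norm in the definition of $\mathcal T_k$. Bernstein's inequality then bounds the mass of the other frequencies from below.

\begin{proposition}\label{pcount}
We have $\sum_{l\in\Z}\tau_l\les1$. Moreover, there are $\ep>0$ and $C$, depending only on $M$ and $A$, such that $G_n(t_0)\le\ep/2$ implies $\tau_l=0$ for all $l\ge n+C$.
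\end{proposition}

\begin{proof}
For $m\in\R$ consider the following statement about solutions of mass at most $M$.

\smallskip
\noindent$(\mathrm P_m)$ \emph{There is an integer $C_m$ such that, if $G_n(t)\le m$ for some $n\in\Z$ and some $t\in\R$, then $\sum_{l\ge n-c_0}\tau_l\le C_m$ for every compact interval $I$.}
\smallskip

For $m<0$ it holds vacuously, with $C_m=0$. Let $L\ge c_0$ be a large integer, to be chosen independently of $m$, and let $\ep=\la_{-L}^2$. We will show that $(\mathrm P_m)$ implies $(\mathrm P_{m+\ep})$. Since $\tau_l$ increases with $I$, it suffices to consider intervals containing the given time, which we call $t_0$. So suppose $G_n(t_0)\le m+\ep$. Below, implicit constants do not depend on $m$ or $L$.

{\bf Step 1.} \emph{Choice of a gap.} Choose an integer $d$ with $(1+C_m)\la_{-d}^{1/2}\le\ep$. Then $d\ge4L$. Put $d'=(2C_m+5)d$. By the pigeonhole principle there is an integer $n_*\in[n,n+Md'/\ep]$ with
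\[
G_{n_*}(t_0)-G_{n_*+d'}(t_0)\le\ep .
\]
Recall that $E(f)\les\norm{D^{1/2}f}_{L^2_x}^2$ for $f$ of mass at most $M$, by the Gagliardo-Nirenberg inequality. It follows that
\begin{equation}\label{gap}
\wt a_j+\la_j^{-1}E(u_{\le j}(t_0))\les\ep\qquad\text{for }n_*+d\le j\le n_*+d'-d .
\end{equation}
Set $n_1=n_*+d$, $n_-=n_1-L-c_0$ and $n_+=n_1+d+c_0$. We make the bootstrap assumption
\begin{equation}\label{boot}
G_{n_-}(t)-G_{n_+}(t)\le2\ep_0,\qquad G_{n_1}(t)\le m+2\ep_0\qquad(t\in I).
\end{equation}
At $t=t_0$ these inequalities hold with $\ep$ in place of $2\ep_0$.

{\bf Step 2.} \emph{Concentration above the gap.} By \eqref{quantum} and the first inequality in \eqref{boot},
\begin{equation}\label{empty}
\tau_l=0\qquad\text{for }n_1-L\le l\le n_1+d .
\end{equation}
Suppose $\tau_k\ne0$ for some $k>n_1+d$, and take the least such $k$. For $t\in\mathcal T_k$, \eqref{quantum} and the second inequality in \eqref{boot} give $G_{k+c_0}(t)\le m$. So $(\mathrm P_m)$ applies with $k+c_0$ in place of $n$. In all cases
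\begin{equation}\label{above}
\sum_{l\ge n_1}\tau_l\le C_m .
\end{equation}

{\bf Step 3.} \emph{The gap persists.} By \eqref{barrier}, \eqref{gap}, \eqref{empty} and \eqref{above}, we have $\wt N_{n_1}\les\ep$. At most $C_m$ indices $l\ge n_1$ have $\tau_l\ne0$. So there is $n_2\in[n_++d,\,n_++(2C_m+1)d]$ with $\tau_l=0$ for $|l-n_2|<d$. Then \eqref{gap} holds for $j=n_2$, and \eqref{barrier} gives $\wt N_{n_2}\les\ep$ as well. By \eqref{almost}, for $t\in I$,
\[
G_{n_1}(t)\le m+C\ep,\qquad G_{n_1}(t)-G_{n_2}(t)\les\ep,\qquad E(u_{\le n_1}(t))\les\ep\la_{n_1}.
\]
The energy bound prevents mass from entering the gap from below:
\[
G_{n_-}(t)-G_{n_1}(t)\le2\la_{n_-}^{-1}E(u_{\le n_1}(t))\les\la_L\ep=\ep^{1/2}.
\]
Since $n_2\ge n_+$, we can fix $L$ so large that \eqref{boot} holds with $\ep_0$ in place of $2\ep_0$. By continuity, \eqref{boot} holds for all $t\in\R$. Hence \eqref{above} holds for every compact interval.

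{\bf Step 4.} \emph{Conclusion.} By \eqref{barrier} and \eqref{above}, $\wt N_{n_1+L}\les1+C_m$. Proposition \ref{pconc} then bounds $\tau_l$ for $n-c_0\le l<n_1$ by a constant depending on $m$, because $n_1-n$ is bounded in terms of $m$. This proves $(\mathrm P_{m+\ep})$.

Start the induction at $m=-\ep/2$. In this first step $C_m=0$, so \eqref{above} is the second assertion of the proposition. After finitely many steps we reach $m\ge M$. Then every $n$ satisfies $G_n\le m$, and letting $n\to-\infty$ gives the first assertion.
\end{proof}

We now prove Theorem \ref{thm1}. Take $t_0=0$ and $A>\max(2s,4)$. By Lemma \ref{lprod}(c) at each frequency and Propositions \ref{psmall} and \ref{pcount},
\[
\norm u_{L^6}^6\les\sum_k\norm{P_k(u^3)}_{L^2}^2\les\sum_k\wt N_k\les\sum_k(a_k+\tau_k)\les1 .
\]
As $I$ is arbitrary, this is the first bound in \eqref{main}. The same propositions show that
\begin{equation}\label{env}
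G_n(0)\le\ep/2\quad\Longrightarrow\quad\wt N_k\les\wt a_k+\min\big(1,(\la_n/\la_k)^A\big)\quad\text{for all }k .
\end{equation}
For $s=0$ the second bound in \eqref{main} is the conservation of mass. For $s>0$ and $\phi\neq0$, take the least $n$ with $\la_n^{2s}\ge2\ep^{-1}\norm\phi_{\dot H^s}^2$. Then $G_n(0)\le\ep/2$. Since $0<2s<A$, \eqref{env} gives
\[
\norm{u(t)}_{\dot H^s}^2\les\sum_k\la_k^{2s}\wt N_k\les\sum_k\la_k^{2s}a_k+\la_n^{2s}\les\norm\phi_{\dot H^s}^2 .
\]
This completes the proof of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}

(a) Take $A>\max(2s,4)$. Since $\phi_\nu$ converges in $L^2$, there is a single $n$ for which \eqref{env} applies to every $u_\nu$. The sequence $(\la_k^{2s}\wt a_k)_k$ associated with $\phi_\nu$ converges in $\ell^1$ as $\nu\to\infty$. Therefore
\begin{equation}\label{tails}
\lim_{k\to\infty}\ \sup_{\nu,I}\ \sum_{l\ge k}\la_l^{2s}\wt N_l=0 ,
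\end{equation}
and the high frequencies of $u_\nu(t)$ are uniformly small in $H^s$.

Next we show that mass does not escape to infinity in finite time. Let $0\le\zeta\le1$ be smooth, with $\zeta=0$ on $[-1,1]$ and $\zeta=1$ outside $[-2,2]$. Put
\[
m_{k,R}(t)=\int\zeta(x/R)\,\big(\la_k\psi(\la_k\cdot)*(P_{\le k}u_\nu(t))^2\big)\,dx .
\]
Corollary \ref{clow}, rescaled to frequency $\la_k$, gives
\[
m_{k,R}(t)\le m_{k,R}(0)+C\wt N_k+C_k|t|/R .
\]
Choose first $k$ and then $R$ large, and use \eqref{tails}. We find that for each $T$ the functions $u_\nu(t)$, $|t|\le T$, are tight in $L^2$. Together with \eqref{tails}, this shows that they lie in a compact subset of $H^s$.

By the equation and the $L^6$ bound, $\pa_tu_\nu$ is bounded in $L^2([-T,T]:H^{-2})$. The Arzel\`a-Ascoli theorem now gives precompactness in $C(\R:H^s)$. Along a convergent subsequence, interpolation with the $L^6$ bound gives convergence in $L^3_{\rm loc}(\R^2)$. So the limit solves \eqref{mBO}. The conservation of mass and \eqref{main} pass to the limit.

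(b) For $\phi\in L^2$ and $T\in\mathbb N$ let
\[
\operatorname{osc}_T(\phi)=\lim_{r\to0}\ \sup\norm{u-u'}_{C([-T,T]:L^2)} ,
\]
where the supremum is over pairs of $H^\infty$ solutions whose data lie within distance $r$ of $\phi$ in $L^2$. This function of $\phi$ is upper semicontinuous. Hence
\[
\mathcal G=\{\phi\in L^2:\ \operatorname{osc}_T(\phi)=0\text{ for all }T\}
\]
is a $G_\delta$ subset of $L^2$, and $\mathcal G\cap H^s$ is a $G_\delta$ subset of $H^s$.

We claim that $H^2\subset\mathcal G$. Let $\phi\in H^2$, and let $u$ be a limit of $H^\infty$ solutions whose data converge to $\phi$ in $L^2$ only. Apply \eqref{env} with $A=5$, and pass to the limit for each fixed $k$. We obtain
\[
\sup_t\norm{P_ku(t)}_{L^2_x}^2\les\wt a_k+\min(1,(\la_n/\la_k)^5),
\]
where $\wt a_k$ is now the envelope of $\phi$. Thus $u\in L^\infty(\R:H^2)$. The difference $z$ of two such limits $u$ and $u'$ solves
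\[
z_t+\Hl z_{xx}+(bz)_x=0,\qquad b=u^2+uu'+u'^2,\qquad z(0)=0 .
\]
Since $b_x\in L^\infty(\R^2)$, the $L^2$ energy estimate gives $z=0$. So there is only one limit, and by the precompactness in (a), $\phi\in\mathcal G$. In particular $\mathcal G\cap H^s$ contains $H^\infty$ and is dense in $H^s$.

Finally let $\phi\in\mathcal G\cap H^s$, and let $\phi_\nu\in H^\infty$ converge to $\phi$ in $H^s$. Then $u_\nu$ converges in $C(\R:L^2)$ to a limit that depends only on $\phi$. By (a) the convergence holds in $C(\R:H^s)$. To prove continuity, approximate each element of a convergent sequence in $\mathcal G\cap H^s$ by a sufficiently close $H^\infty$ datum, and apply the same statement. This completes the proof of Theorem \ref{thm2}.

\begin{thebibliography}{99}

\bibitem{Bourgain} J. Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, J. Amer. Math. Soc. 12 (1999).

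\bibitem{Byars} A. Byars, Dispersive decay for the modified Benjamin-Ono equation with small data, arXiv:2611.17444.

\bibitem{CLS} L. Campos, F. Linares, T. S. R. Santos, Large data scattering for the defocusing $k$-dispersion generalized Benjamin-Ono equation in the energy space, arXiv:2606.06463.

\bibitem{CGT} J. Colliander, M. Grillakis, N. Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations, Comm. Pure Appl. Math. 62 (2009).

\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$, J. Amer. Math. Soc. 16 (2003).

\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$, Ann. of Math. 167 (2008).

\bibitem{CC} A. C\'ordoba, D. C\'ordoba, A pointwise estimate for fractionary derivatives with applications to partial differential equations, Proc. Natl. Acad. Sci. USA 100 (2003).

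\bibitem{Dod1} B. Dodson, Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation, Ann. PDE 3 (2017).

\bibitem{Dod2} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, Adv. Math. 285 (2015).

\bibitem{Guo} Z. Guo, Local well-posedness and a priori bounds for the modified Benjamin-Ono equation without using a gauge transformation, arXiv:0807.3764.

\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume, M. Vi\c san, Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$, arXiv:2204.12548.

\bibitem{HN} N. Hayashi, P. I. Naumkin, Large time asymptotics of solutions to the generalized Benjamin-Ono equation, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{IMT} M. Ifrim, R. Martinez, D. Tataru, Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS, arXiv:2608.17156.

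\bibitem{IT1} M. Ifrim, D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, Forum Math. Pi 11 (2023).

\bibitem{IT4} M. Ifrim, D. Tataru, Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations, arXiv:2410.10052.

\bibitem{KK} C. E. Kenig, K. D. Koenig, On the local well-posedness of the Benjamin-Ono and modified Benjamin-Ono equations, Math. Res. Lett. 10 (2003).

\bibitem{KT} C. E. Kenig, H. Takaoka, Global wellposedness of the modified Benjamin-Ono equation with initial data in $H^{1/2}$, Int. Math. Res. Not. (2006).

\bibitem{KimKwon} K. Kim, S. Kwon, Scattering for defocusing generalized Benjamin-Ono equation in the energy space $H^{1/2}(\R)$, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{KochTataru} H. Koch, D. Tataru, A priori bounds for the 1D cubic NLS in negative Sobolev spaces, Int. Math. Res. Not. (2007).

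\bibitem{MP} Y. Martel, D. Pilod, Construction of a minimal mass blow up solution of the modified Benjamin-Ono equation, Math. Ann. 369 (2017).

\bibitem{MR} L. Molinet, F. Ribaud, Well-posedness results for the generalized Benjamin-Ono equation with arbitrary large initial data, Int. Math. Res. Not. (2004).

\bibitem{PV} F. Planchon, L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Schippa} R. Schippa, On a priori estimates and existence of periodic solutions to the modified Benjamin-Ono equation below $H^{1/2}(\mathbb T)$, arXiv:1704.07174.

\bibitem{Tao} T. Tao, Two remarks on the generalised Korteweg-de Vries equation, Discrete Contin. Dyn. Syst. 18 (2007).

\end{thebibliography}

\end{document}
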